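\documentclass[pra,aps]{revtex4}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\I{\mathbb{I}}
\def\Sc{\mathcal{S}}
\def\LL{\widehat{\bf L}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\sect#1{\medskip{\it #1.}---}
\def\stat#1{\smallskip\noindent{\bf #1.}\ }
\def\pf{\smallskip\noindent{\it Proof.}\ }
\def\done{\hfill$\square$\smallskip}

\begin{document}
\title{\large Global well-posedness of multi-L\'evy-index and mixed fractional
soliton hierarchies in $H^s$, $s>-1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent{\bf Abstract.} We study the Cauchy problem on the line for the integrable multi-L\'evy-index and mixed fractional nonlinear Schr\"odinger (NLS), complex modified Korteweg-de Vries (cmKdV) and mKdV hierarchies. Every defocusing equation is globally well-posed in $H^s(\R)$ for all $s>-1/2$, and its solutions depend continuously on the L\'evy indexes. The same holds for any locally H\"older dispersion relation. The focusing equations of integer order are well-posed in the same range, whereas one nonzero L\'evy index makes the known two-soliton solutions discontinuous in their initial data. The range $s>-1/2$ is optimal for the family, and was known before for the cubic NLS and mKdV equations. The proof approximates each flow by Darboux transformations and controls the error by a maximum principle in the spectral plane.
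\end{abstract}

\maketitle

\sect{Introduction}The inverse scattering transform (IST) linearizes a large family of nonlinear wave equations, including the NLS, mKdV and Hirota equations, each labelled by a polynomial dispersion relation~\cite{ggkm,zs,akns}. Media with anomalous transport call for non-integer powers instead~\cite{mk,laskin}. Ablowitz, Been and Carr found that a fractional power of the recursion operator gives a nonlinear Riesz derivative compatible with the IST~\cite{abc1,abc2}. Equations of higher order and of derivative type followed~\cite{wzy,zwy,alz}. Yan~\cite{yan} gave each term its own L\'evy index, which produced the multi-L\'evy-index and mixed fractional hierarchies. These papers express the equations through squared eigenfunctions and compute multi-soliton solutions. They leave open whether general data have solutions that depend continuously on the data, and we know of no later work on this point.

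The Cauchy theory is incomplete even at integer order. Harrop-Griffiths, Killip and Vi\c san~\cite{hkv} proved that the cubic NLS and mKdV equations are well-posed in $H^s(\R)$ for $s>-1/2$, using local smoothing estimates designed for each of the two. For order $\ell\ge4$, the results in $H^s$ known to us require $s\ge(\ell-2)/4$~\cite{gr,adams}; the related KdV and Gardner hierarchies are treated in Ref.~\cite{kkl}. Recently Kotani, Wang, Xu and Zhang~\cite{kwxz} constructed the flows of order at most $N$ for data in $W^{2N+1,\infty}$, with no decay assumption.

The question is thus which signs, indexes and data give a well-posed evolution. We show that all defocusing equations, and all focusing equations of integer order, are well-posed for $s>-1/2$ (Theorem 1). We write the defocusing fractional equations in a form that needs no scattering data (Theorem 2). We also show that the focusing fractional equations are ill-posed (Theorem 3).

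The comparison of commuting flows is due to Killip and Vi\c san~\cite{kv}. Our a priori bounds follow Refs.~\cite{kvz,kt}. The Darboux transformation is classical (see Ref.~\cite{tu}), and approximation by rational factors is also used in Ref.~\cite{kwxz}. The main new ingredient is Lemma 4. It takes the place of local smoothing, and it does not depend on the size of the dispersion relation at high frequencies.

\sect{Multi-L\'evy-index and mixed fractional hierarchies and their flows}Consider the Zakharov-Shabat problem
\be\label{zs}
\Psi_x=(-ik\sigma_3+U)\Psi,\qquad U=\begin{pmatrix}0&q\\ r&0\end{pmatrix},\qquad r=-\sigma\bar q,
\ee
where $\sigma=1$ is the focusing case and $\sigma=-1$ the defocusing case. With ${\bf q}=(r,q)^{\rm T}$ and $\partial^{-1}=\int_{-\infty}^x$, the hierarchy of Ref.~\cite{yan} reads, after rescaling its coefficients,
\be\label{eq}
iq_t=\big[\omega(\LL){\bf q}\big]_2,\qquad
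\LL=\frac1{2i}\begin{pmatrix}\partial-2r\partial^{-1}q&2r\partial^{-1}r\\ -2q\partial^{-1}q&-\partial+2q\partial^{-1}r\end{pmatrix},
\ee
\be\label{om}
\omega(k)=\sum_{\ell=2}^n c_\ell\,k^\ell|k|^{2\epsilon_\ell},\qquad c_\ell\in\R,\quad 0\le\epsilon_\ell<1 .
\ee
Here $[\,\cdot\,]_2$ is the second component. A linear wave $e^{i\xi x}$ has frequency $\omega(-\xi/2)$. The choices $\omega=4k^2$ and $\omega=8k^3$ give the NLS and cmKdV equations. Odd $\omega$ and real $q$ give the mKdV hierarchy.

Let $q$ be in the Schwartz space $\Sc$ and $\im k\ge0$. Let $e^{-ikx}u$ and $e^{ikx}v$ solve (\ref{zs}), with $u\to(1,0)^{\rm T}$ as $x\to-\infty$ and $v\to(0,1)^{\rm T}$ as $x\to+\infty$. Put
\[
a=\det(u,v),\qquad M(x,k)=(u/a,\ v),\qquad M(x,\bar k)=J\overline{M(x,k)}J^{-1},\qquad J=\begin{pmatrix}0&1\\-\sigma&0\end{pmatrix}.
\]
Let $\Sc_*$ consist of those $q\in\Sc$ for which $a$ has no real zeros and only simple zeros $k_j\in\C^+$. For $\sigma=-1$ there are no zeros and $\Sc_*=\Sc$. We use the following classical facts~\cite{akns,bc,ft}.
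\begin{itemize}
\item[(F1)] For $q\in\Sc_*$ we have $\det M=1$, $M=\I+M^{(1)}/k+o(1/k)$ and $q=2iM^{(1)}_{12}$. Moreover,
\[
M_+=M_-V\ \ \mbox{on }\R,\qquad V=\begin{pmatrix}1+\sigma|\rho|^2&\sigma\bar\rho e^{-2ikx}\\ \rho e^{2ikx}&1\end{pmatrix},\qquad u(k_j)=\gamma_je^{2ik_jx}v(k_j).
\]
\item[(F2)] $\Sc_*$ is dense in $\Sc$. The map $q\mapsto(\rho,k_j,\gamma_j)$ is a bijection of $\Sc_*$ onto the data with $\rho\in\Sc$, finitely many distinct $k_j$, and $\gamma_j\ne0$. For $\sigma=-1$ the data are the $\rho\in\Sc$ with $\sup|\rho|<1$. Both $q$ and $M$ depend smoothly on $(\rho,\gamma_j)$, and $a$ depends only on $|\rho|$ and the $k_j$.
\end{itemize}
Let $\omega$ be real and smooth on $\R$ with polynomially bounded derivatives, and defined at the $k_j$. We define $\Phi_\omega q\in\Sc_*$ by
\be\label{flow}
\rho(k)\mapsto e^{i\omega(k)}\rho(k),\qquad \gamma_j\mapsto e^{i\omega(k_j)}\gamma_j .
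\ee
These maps commute and preserve $a$. For polynomial $\omega$, $\Phi_{t\omega}q$ is the classical solution of (\ref{eq}).

Let $\mathcal W_{-1}$ be the set of real functions on $\R$ that belong to $C^\alpha_{\rm loc}$ for some $\alpha>0$. A sequence converges in $\mathcal W_{-1}$ if it converges in one $C^\alpha_{\rm loc}$. Let $\mathcal W_{1}$ be the set of entire functions that are real on $\R$, with locally uniform convergence. In both cases every element is a limit of real polynomials.

\stat{Theorem 1}{\it Let $s>-1/2$ and $\sigma=\pm1$. The map $(\omega,q)\mapsto\Phi_\omega q$, defined for real polynomials $\omega$ and $q\in\Sc_*$, has a unique sequentially continuous extension
\[
\Phi:\mathcal W_\sigma\times H^s(\R)\to H^s(\R).
\]
It satisfies $\Phi_{\omega+\omega'}=\Phi_\omega\Phi_{\omega'}$, and $\|\Phi_\omega q\|_{H^s}$ is bounded in terms of $s$ and $\|q\|_{H^s}$ alone. Each $\Phi_\omega$ is weakly sequentially continuous, and it preserves real data if $\omega$ is odd. For $\sigma=-1$ it agrees with (\ref{flow}) for all smooth $\omega$ with polynomially bounded derivatives.}

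\smallskip
Taking $q(t)=\Phi_{t\omega}q_0$ gives global well-posedness in the sense of Ref.~\cite{hkv}: the solution map extends uniquely and continuously to $\R\times H^s$. Theorem 2 below identifies $q(t)$ with the solution of (\ref{eq}) for fractional $\omega$. The following cases are included.
\begin{itemize}
\item[i)] All defocusing multi-index and mixed fractional NLS, Hirota, cmKdV and mKdV equations. Their solutions are continuous in $c_\ell$ and $\epsilon_\ell$, and tend to the integer-order solutions as all $\epsilon_\ell\to0$.
\item[ii)] Defocusing flows with a continuum of indexes, $\omega=\sum_{\ell=1}^n\int_0^1k^\ell|k|^{2\epsilon}d\mu_\ell(\epsilon)$, where the $\mu_\ell$ are finite signed measures.
\item[iii)] The integer-order hierarchy, of every order and for both signs.
\end{itemize}
The theorem is false for $s\le-1/2$, since the cubic NLS equation then has instantaneous norm inflation (see Ref.~\cite{hkv}).

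\sect{Weyl functions and conserved norms}Until Step 3 of the proof of Theorem 1 we fix $-1/2<s<0$. For $\kappa\ge1$ put
\[
\|q\|_{s,\kappa}^2=\int(4\kappa^2+\xi^2)^s|\hat q(\xi)|^2d\xi,\qquad \delta_\kappa(q)=\kappa^{-1/2-s}\|q\|_{s,\kappa},
\]
with the unitary Fourier transform. At $k=z$, the Weyl functions $f=v_1/v_2$ and $g=u_2/u_1$ obey
\be\label{ric}
f_x=-2izf+q+\sigma\bar qf^2,\qquad g_x=2izg-\sigma\bar q-qg^2 .
\ee

\stat{Lemma 1}{\it There is $\delta_0>0$ such that the following hold when $|\re z|\le1\le\kappa=\im z$, $q\in H^s$ and $\delta=\delta_\kappa(q)\le\delta_0$.

(a) Equations (\ref{ric}) have unique small solutions $f,g\in H^{s+1}$, with $\|f\|_{s+1,\kappa}\le C\|q\|_{s,\kappa}$ and $\|f\|_\infty\le C\delta$. The map $q\mapsto f$ is injective and continuous. It takes weakly convergent sequences to locally uniformly convergent ones. The same is true of $g$.

(b) If $q\in\Sc$, these solutions are the Weyl functions, and $|a(z)-1|+\sup_x\|M(x,z)-\I\|\le C\delta$.

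(c) For $z=i\kappa$,
\be\label{A}
A(\kappa;q):=2\kappa\int\frac{|f|^2\,dx}{1+\sigma|f|^2}=\int\frac{2\kappa|\hat q|^2\,d\xi}{4\kappa^2+\xi^2}+O(\delta^4),
\ee
and $A(\kappa;q)=-\sigma\log|a(i\kappa)|$ if $q\in\Sc$.}

\pf The space $H^{s+1}$ is an algebra and multiplies $H^s$. Scaling gives
\[
\|f\|_\infty\le C\kappa^{-1/2-s}\|f\|_{s+1,\kappa},\qquad
\|fq\|_{s,\kappa}\le C\kappa^{-1/2-s}\|f\|_{s+1,\kappa}\|q\|_{s,\kappa}.
\]
Hence $f\mapsto(2iz+\partial)^{-1}(q+\sigma\bar qf^2)$ is a contraction of the ball $\kappa^{-1/2-s}\|f\|_{s+1,\kappa}\le C\delta_0$. Injectivity follows from
\be\label{inv}
q=\frac{w-\sigma f^2\bar w}{1-|f|^4},\qquad w=f_x+2izf .
\ee
If $q_j\rightharpoonup q$, a subsequence of the $f_j$ converges in $H^{s'+1}_{\rm loc}$ for $-1/2<s'<s$. This suffices to pass to the limit in (\ref{ric}), and uniqueness identifies the limit. The argument for $g$ is the same.

For $q\in\Sc$, the Jost solutions are recovered from $v_2=\exp(\sigma\int_x^\infty\bar qf)$ and $u_1=\exp(\int_{-\infty}^xqg)$, and $a=\exp(\sigma\int_\R\bar qf)$. Indicators of half-lines are bounded multipliers on $H^{-s}$, and $\|f\|_{-s,\kappa}\le\kappa^{-1-2s}\|f\|_{s+1,\kappa}$. So the three exponents are $O(\delta^2)$, which gives (b).

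For $z=i\kappa$, (\ref{ric}) gives
\[
\sigma\partial_x\log(1+\sigma|f|^2)=\frac{4\kappa|f|^2}{1+\sigma|f|^2}+2\re(\bar qf).
\]
Thus $A=-\re\int\bar qf$, first on $\Sc$ and then by continuity. Since $\|f+(2\kappa-\partial)^{-1}q\|_{s+1,\kappa}\le C\delta^2\|q\|_{s,\kappa}$, (c) follows.\done

Fix $B>0$, and take $\kappa_0\ge1$ so large that $B\kappa_0^{-1/2-s}$ is much smaller than $\delta_0$. Constants may now depend on $s$ and $B$. Put
\[
\Sigma=\{z:\ |\re z|\le1,\ \im z\ge\kappa_0\},\qquad \beta_z(k)=-i\log\frac{k-z}{k-\bar z}\quad(z\in\Sigma),
\]
with vertical cuts inside $\Sigma$ and $\bar\Sigma$. If $q\in\Sc_*$ and $\|q\|_{H^s}<B$, no $k_j$ lies in $\Sigma$, by Lemma 1(b). For $\sigma=-1$, we call $\omega$ {\it admissible} if it is real and smooth with polynomially bounded derivatives. For $\sigma=1$, we call it admissible if it is a real linear combination of monomials and functions $\beta_z$. The set
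\[
\mathcal O=\{\Phi_\omega q:\ q\in\Sc_*,\ \|q\|_{H^s}<B,\ \omega\ \mbox{admissible}\}
\]
is then well defined, and is invariant under all admissible flows.

\stat{Lemma 2}{\it If $q\in\Sc_*$, $\|q\|_{H^s}<B$, $\omega$ is admissible and $\kappa\ge\kappa_0$, then $\|\Phi_\omega q\|_{s,\kappa}\le C_0\|q\|_{s,\kappa}$, where $C_0$ depends only on $s$.}

\pf The quantity $\mathcal E=\int_\kappa^\infty\tau^{2s}A(\tau;q)\,d\tau$ depends only on $a$. By (\ref{A}), its quadratic part is comparable to $\|q\|_{s,\kappa}^2$ and its remainder is $O(\delta_\kappa^2\|q\|_{s,\kappa}^2)$. So $\mathcal E$ is comparable to $\|q\|_{s,\kappa}^2$ while $\delta_\kappa$ is small. A continuity argument along $t\mapsto\Phi_{t\omega}q$ finishes the proof.\done

In particular $\mathcal O$ is bounded, and Lemma 1 applies on its weak closure for every $z\in\Sigma$.

\sect{Darboux transformations and a maximum principle}Let $q\in\mathcal O$ and $\tilde q=\Phi_\omega q$, and mark the objects belonging to $\tilde q$ with a tilde. Define
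\be\label{T}
T=\widetilde M\,e^{-i\omega\sigma_3/2}M^{-1}.
\ee
Wherever $\omega$ is holomorphic, so is $T$. Indeed, $\widetilde V=e^{-i\omega\sigma_3/2}Ve^{i\omega\sigma_3/2}$, so $T$ has no jump across $\R$. In $\C^+$,
\[
aT=e^{-i\omega/2}\,\tilde u\,(v_2,-v_1)-e^{i\omega/2}\,\tilde v\,(u_2,-u_1),
\]
which vanishes at $k_j$ by (F1) and (\ref{flow}). The points $\bar k_j$ are handled by symmetry.

Let $\D_R=\{|k|<R\}$, and let $\mathcal B$ be the additive group generated by the real constants and the $\beta_z$.

\stat{Lemma 3}{\it For $q\in\mathcal O$, $c\in\R$ and $z\in\Sigma$, with $f,g$ evaluated at $z$,
\be\label{dar}
\Phi_cq=e^{-ic}q,\qquad \Phi_{\beta_z}q=q+\frac{4(\im z)f}{1+\sigma|f|^2},\qquad \Phi_{-\beta_z}q=q+\frac{4\sigma(\im z)\bar g}{1+\sigma|g|^2}.
\ee
For every $R$, each real polynomial is a uniform limit on $\D_R$ of elements of $\mathcal B$ that are holomorphic there.}

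\pf For $\omega=c$, conjugate (\ref{zs}) by $e^{-ic\sigma_3/2}$. For $\omega=\beta_z$, the matrix $\widetilde M\,{\rm diag}(k-\bar z,k-z)M^{-1}$ is a scalar multiple of $T$, so it has no jump and no poles. By Liouville's theorem it equals $k-\Lambda(x)$, with $\Lambda_{12}=(q-\tilde q)/2i$. It annihilates $(f,1)^{\rm T}$ at $k=z$ and $(1,-\sigma\bar f)^{\rm T}$ at $k=\bar z$. Hence $\Lambda_{12}=(z-\bar z)f/(1+\sigma|f|^2)$. For $-\beta_z$, exchange the diagonal entries; the null vectors become $(1,g)^{\rm T}$ and $(\bar g,-\sigma)^{\rm T}$.

Let $z$ be interior to $\Sigma$ with $|z|>2R$, and let $b\in\C$. Then
\[
j(\beta_{z-ib/j}-\beta_z)\to\frac b{k-z}+\frac{\bar b}{k-\bar z}\qquad(j\to\infty)
\]
uniformly on $\D_R$. Finite sums of such limits approximate every real polynomial, by Runge's theorem and symmetrization.\done

For $\sigma=-1$ we also need the infinitesimal form of (\ref{flow}). Put $P=M\sigma_3M^{-1}$. In $\C^+$,
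\be\label{P}
P=h\begin{pmatrix}1+fg&-2f\\ 2g&-1-fg\end{pmatrix},\qquad h=\frac1{1-fg}.
\ee
Along $\Phi_{t\omega}q$ we have $V_t=-\frac i2\omega[\sigma_3,V]$, so $W=M_tM^{-1}$ has the additive jump $\frac i2\omega(P_+-P_-)$. The Plemelj formula and (F1) give
\be\label{W}
W(z)=\frac1{4\pi}\int_\R\frac{\omega(k)(P_+-P_-)}{k-z}\,dk,\qquad
iq_t=\frac1{2\pi}\int_\R\omega(k)(P_+-P_-)_{12}\,dk .
\ee
The second formula is the squared-eigenfunction form of (\ref{eq}), since $(P_+-P_-)_{12}=2\bar\rho\,\bar v_2^2e^{-2ikx}-2\rho\,v_1^2e^{2ikx}$.

We measure distances by
\[
d(q,q')=\sup_x e^{-|x|}\,|f(x,i\kappa_0;q)-f(x,i\kappa_0;q')| .
\]

\stat{Lemma 4}{\it There is $\vartheta>0$ such that the following hold for all $q\in\mathcal O$, admissible $\omega$ and $R\ge8\kappa_0$.

(a) If $\omega|_{(-R,R)}$ extends holomorphically to $\D_R$ with $|\omega|\le\nu\le1$, then
\[
d(\Phi_\omega q,q)\le C\,(\nu+R^{-1/2-s})^\vartheta ,
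\]
where $C$ is independent of $R$ and $\omega$.

(b) If $\sigma=-1$, $0<\alpha<1$ and $\omega$ is supported in $[-R,R]$, then $d(\Phi_\omega q,q)\le C_{R,\alpha}\|\omega\|_{C^\alpha}$.}

\pf Fix $x$. All bounds below are uniform in $x$.

(a) We first show that in $\C^+$
\be\label{F}
\|M\|\le2/|F|,\qquad F\ \mbox{holomorphic},\qquad |F|\le1,\qquad |F(iR)|\ge1/2 .
\ee
Equation (\ref{zs}) gives
\[
\partial_x(|u_1|^2+\sigma|u_2|^2)=-4\sigma(\im k)|u_2|^2,\qquad \partial_x(|v_2|^2+\sigma|v_1|^2)=4\sigma(\im k)|v_1|^2 .
\]
If $\sigma=1$, then $|u|,|v|\le1$, so $|a|\le1$, and we take $F=a$. If $\sigma=-1$, then $|u_1|^2\ge1+|u_2|^2$ and $|v_2|^2\ge1+|v_1|^2$. So $|a|\ge1$ and $|f|,|g|<1$, and we take $F=1/(u_1v_2)$. The bound at $iR$ is Lemma 1(b).

The map $\zeta=(k-iR)/(k+iR)$ takes $\C^+$ onto the unit disc, and $|\zeta'|\ge1/(2R)$ on $\D_R\cap\C^+$. The sub-mean-value inequality for $\log|F|$ on the unit disc therefore gives, for area measure $dS$,
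\[
\int_{\D_R\cap\C^+}\log\frac1{|F|}\,dS\le4\pi R^2\log\frac1{|F(iR)|}\le CR^2 .
\]
The same holds for $\widetilde F$. Since $\|M^{-1}\|=\|M\|$ and $\|M(\bar k)\|=\|M(k)\|$, we obtain $\int_{\D_R}\log^+\|T\|\,dS\le CR^2$. Now $T$ is holomorphic in $\D_R$, so $\log\|T\|$ is subharmonic there. Hence $\|T\|\le C$ on $\D_{R/2}$.

On the segment $[iR/8,iR/4]$, Lemma 1(b) for $q$ and $\tilde q$ gives $\|T-\I\|\le C(\nu+R^{-1/2-s})$. By scale invariance, the harmonic measure of this segment in $\D_{R/2}$ is at least an absolute constant $\vartheta>0$ at all points with $|k|\le R/8$. The two-constants theorem gives
\[
\|T(i\kappa_0)-\I\|\le C(\nu+R^{-1/2-s})^\vartheta .
\]
Finally, at $i\kappa_0$ we have $\tilde v=e^{-i\omega/2}Tv$, and both $v$ and $\tilde v$ are close to $(0,1)^{\rm T}$. This proves (a).

(b) By (\ref{P}), $\|P\|\le C|h|$. Also $\re h>0$ in $\C^+$ and $|h(i\kappa_0)|\le2$. The Herglotz representation gives $ih(k)=c+\int\frac{1+\lambda k}{\lambda-k}d\mu(\lambda)$, where $\mu$ is a measure on $\R\cup\{\infty\}$ and $|c|+\|\mu\|\le C$. Consequently, for $0<y\le1$,
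\be\label{h}
|h(iy)|\le C/y,\qquad \int_{-R-1}^{R+1}|h(\xi+iy)|\,d\xi\le C_R\log(2/y).
\ee
Extend $\omega$ as in Ref.~\cite{dy} by $\check\omega(\xi+iy)=\chi(y)\int\omega(\xi+|y|\tau)\varphi(\tau)d\tau$. Here $\chi,\varphi\in C_c^\infty(-\frac12,\frac12)$, $\chi(0)=1$ and $\int\varphi=1$. Then $|\bar\partial\check\omega|\le C\|\omega\|_{C^\alpha}|y|^{\alpha-1}$. Green's formula in each half-plane turns (\ref{W}) into
\[
W(i\kappa_0)=\frac i{2\pi}\int_\C\frac{\bar\partial\check\omega(k)\,P(k)}{k-i\kappa_0}\,dS .
\]
By (\ref{h}), $\|W(i\kappa_0)\|\le C_{R,\alpha}\|\omega\|_{C^\alpha}$ along the whole path $\Phi_{t\omega}q\in\mathcal O$. Integrating $M_t=WM$ over $0\le t\le1$ proves (b).\done

\sect{Global well-posedness}We now prove Theorem 1. Uniqueness of the extension follows from density.

\smallskip\noindent{\it Step 1: construction in the weak topology.} Let $\mathcal K$ be the weak closure of $\mathcal O$ in $H^s$. It is weakly compact and contains all $q$ with $\|q\|_{H^s}<B$. By Lemma 1(a), $d$ is a metric for its weak topology. By (\ref{dar}) and Lemma 1(a), every $\Phi_\omega$ with $\omega\in\mathcal B$ extends to a continuous map of $(\mathcal K,d)$ into itself.

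Let $\omega_j$ be admissible with $\omega_j\to\omega\in\mathcal W_\sigma$. For $\sigma=1$ this means that, on each disc, $\omega_j$ is eventually holomorphic and converges uniformly. We claim that
\be\label{cau}
\sup_{q\in\mathcal O}d(\Phi_{\omega_j}q,\Phi_{\omega_l}q)\to0\qquad(j,l\to\infty).
\ee
As the flows commute and $\mathcal O$ is invariant, this supremum equals $\sup_{q\in\mathcal O}d(\Phi_{\omega_j-\omega_l}q,q)$. For $\sigma=1$, apply Lemma 4(a). For $\sigma=-1$, split $\omega_j-\omega_l$ by a smooth cutoff that equals $1$ on $[-R,R]$ and is supported in $[-2R,2R]$. Apply Lemma 4(b) to the inner part, and Lemma 4(a) with $\nu=0$ to the outer part. In both cases the upper limit in (\ref{cau}) is at most $CR^{-(1/2+s)\vartheta}$. Letting $R\to\infty$ proves the claim.

By Lemma 3, every $\omega\in\mathcal W_\sigma$ is the limit of such a sequence from $\mathcal B$. So $\Phi_\omega:=\lim\Phi_{\omega_j}$ exists uniformly on $\mathcal K$ and is continuous there. By (\ref{cau}), it does not depend on the sequence, and it agrees with (\ref{flow}) on $\mathcal O$ when $\omega$ is admissible. The group law passes to uniform limits. A diagonal argument shows that $\Phi_{\omega_j}\to\Phi_\omega$ uniformly on $\mathcal K$ whenever $\omega_j\to\omega$ in $\mathcal W_\sigma$. Hence
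\be\label{weak}
\omega_j\to\omega,\quad q_j\rightharpoonup q\qquad\Longrightarrow\qquad\Phi_{\omega_j}q_j\rightharpoonup\Phi_\omega q .
\ee
Taking polynomials $\omega_j$ and $q_j\in\Sc_*$ shows that $\Phi_\omega q$ does not depend on $B$ or $s$.

The scattering data of $\bar q$ are $\overline{\rho(-k)}$, $-\bar k_j$ and $\bar\gamma_j$. So $\overline{\Phi_\omega q}=\Phi_{-\omega(-\,\cdot)}\bar q$ on $\Sc_*$, and by (\ref{weak}) on $H^s$. Thus odd $\omega$ preserve real data.

\smallskip\noindent{\it Step 2: norm continuity.} Let $\|q\|_{H^s}<B$. Take $q_j\in\Sc_*$ converging to $q$ in norm, and polynomials $\omega_j\to\omega$. By (\ref{weak}), Lemmas 1 and 2 and Fatou's lemma, for $\kappa\ge\kappa_0$,
\be\label{lsc}
\|\Phi_\omega q\|_{s,\kappa}\le C_0\|q\|_{s,\kappa},\qquad A(\kappa;\Phi_\omega q)\le A(\kappa;q).
\ee
The first bound places $\Phi_\omega q$ in a larger ball that does not depend on $\omega$. Apply the second bound in that ball to $\Phi_\omega q$ and $-\omega$. This gives $A(\kappa;\Phi_\omega q)=A(\kappa;q)$ for all $\kappa\ge\kappa_1(B)$.

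Now let $\omega_j\to\omega$ and $q_j\to q$ in $H^s$. Let $f_j$ and $f$ be the Weyl functions of $\Phi_{\omega_j}q_j$ and $\Phi_\omega q$ at $i\kappa_1$. Then $f_j\to f$ pointwise, and the integrals defining $A$ converge. By Scheff\'e's lemma their nonnegative integrands converge in $L^1$, so $f_j\to f$ in $L^2$. Being bounded in $H^{s+1}$, the $f_j$ converge in $H^{s'+1}$ for $-1/2<s'<s$. By (\ref{inv}), $\Phi_{\omega_j}q_j\to\Phi_\omega q$ in $H^{s'}$. By (\ref{lsc}), $\sup_j\|\Phi_{\omega_j}q_j\|_{s,\kappa}\to0$ as $\kappa\to\infty$. The high-frequency tails are thus uniformly small, and the convergence holds in $H^s$.

\smallskip\noindent{\it Step 3: the range $s\ge0$.} Write $s=m+\theta$ with $m$ an integer and $0\le\theta<1$, and put
\[
\mathcal T_N(q)=\int\xi^{2m+2}(N^2+\xi^2)^{\theta-1}|\hat q|^2d\xi .
\]
We show that, for $q$ in a ball of $H^s$, all $\omega$ and all large $N$,
\be\label{tail}
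\|\Phi_\omega q\|_{H^s}\le C,\qquad \mathcal T_N(\Phi_\omega q)\le C\,\mathcal T_N(q)+CN^{-c},\qquad c>0 .
\ee
Since $\mathcal T_N$ controls the $H^s$ tail and tends to $0$ uniformly on compact sets, (\ref{tail}) and the case $s=-1/4$ give the theorem. By Fatou's lemma we may take $q\in\Sc_*$ and $\omega$ polynomial.

Let $A_{\rm nl}=\sigma\re\int\bar q\,(2\kappa-\partial)^{-1}(\bar qf^2)$ be the remainder in (\ref{A}). For large $\kappa$, (\ref{ric}) gives $\|f\|_\infty\le C\kappa^{-1/2}\|q\|_2$ and $\|f\|_4\le\kappa^{-1}\|q\|_4$. Therefore
\be\label{n0}
|A_{\rm nl}|\le C\min\big(\kappa^{-2}\|q\|_2^4,\ \kappa^{-3}\|q\|_4^4\big).
\ee
For $m\ge1$, uniformly on bounded subsets of $H^m$,
\be\label{nm}
A_{\rm nl}=\sum_{j\le2m+2}b_j(q)\kappa^{-j}+O(\kappa^{-2m-3}).
\ee
To see this, iterate (\ref{ric}). The part of $\int\bar qf$ of degree $2p\ge4$ is a sum of at most $4^p$ multilinear forms with symbols $\pm\prod_{e=1}^{2p-1}(2\kappa-i\zeta_e)^{-1}$. Each $\zeta_e$ is a partial sum of the $2p$ frequencies, whose total is zero. Taylor expansion in the $\zeta_e$ through the power $\kappa^{-2m-2}$ leaves an error of at most
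\[
C^p\kappa^{-\max(2m+3,\,2p-1)}(1+|\xi'|)^m(1+|\xi''|)^m ,
\]
where $\xi',\xi''$ are the two largest frequencies. By Young's inequality, the frequency factors contribute at most $C^p\|q\|_{H^m}^2\|\hat q\|_{L^1}^{2p-2}$. The sum over $p$ converges for large $\kappa$, which proves (\ref{nm}).

For $\tilde q=\Phi_\omega q$, put
\[
\Delta_m(\kappa)=\int\frac{\xi^{2m+2}}{4\kappa^2+\xi^2}\big(|\hat{\tilde q}|^2-|\hat q|^2\big)d\xi .
\]
Expand the quadratic part of (\ref{A}) in powers of $\xi^2/\kappa^2$ and use $A(\kappa;\tilde q)=A(\kappa;q)$. It follows that $(2\kappa)^{-2m-1}\Delta_m$ is a polynomial in $1/\kappa$ of degree at most $2m+2$, plus the errors in (\ref{n0}) or (\ref{nm}). The polynomial vanishes, because $\Delta_m=O(\kappa^{-2})$ for Schwartz functions. In particular $\|\tilde q\|_2=\|q\|_2$. Moreover, $|\Delta_0|\le C\kappa^{-1}$ on bounded subsets of $L^2$, and $|\Delta_m|\le C\kappa^{-2}$ whenever $q$ and $\tilde q$ are bounded in $H^{\max(m,1/4)}$.

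These estimates give the second bound in (\ref{tail}): directly if $\theta=0$, and after integration against $\kappa^{2\theta-1}d\kappa$ over $[N,\infty)$ if $\theta>0$. We use the $\kappa^{-1}$ estimate for $s<1/2$, which supplies the $H^{1/4}$ bound, and the $\kappa^{-2}$ estimate otherwise. The limit of $4\kappa^2\Delta_m$ as $\kappa\to\infty$ bounds $\tilde q$ in $H^{m+1}$ when $q$ is bounded there. Induction on $m$ proves (\ref{tail}) and Theorem 1.\done

\sect{Explicit form of the defocusing fractional hierarchy}Let $\sigma=-1$, let $\omega$ be given by (\ref{om}), and let $q\in H^{n+2}$. For Schwartz approximations of $q$, the functions $f,g$ are bounded by $1$ on $\C^+$ and converge on $\Sigma$. By Vitali's theorem they converge on $\C^+$. This defines $f,g$ for every $z\in\C^+$, continuously in $q$. Let $p_j=[\LL^j{\bf q}]_2$ be the differential polynomials of the integer-order hierarchy, and define
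\[
G_0(z)=\frac{-2if}{1-fg},\qquad G_0(\bar z)=\frac{-2i\bar g}{1-\bar f\bar g}\quad(z\in\C^+),\qquad G_{j+1}(k)=kG_j(k)+p_j .
\]

\stat{Theorem 2}{\it For $q_0\in H^{n+2}$, the function $q(t)=\Phi_{t\omega}q_0$ lies in $C(\R;H^{n+2})\cap C^1(\R;L^2_{\rm loc})$ and solves
\be\label{exp}
iq_t=\sum_{\epsilon_\ell=0}c_\ell\,p_\ell+\sum_{\epsilon_\ell>0}c_\ell\,\frac{\sin\pi\epsilon_\ell}{\pi}\int_0^\infty\big[G_{\ell+1}(i\kappa)+G_{\ell+1}(-i\kappa)\big]\kappa^{2\epsilon_\ell-1}d\kappa .
\ee
For $q_0\in\Sc$ it is the IST solution of (\ref{eq}), that is, its reflection coefficient is $e^{it\omega}\rho_0$.}

\pf First let $q\in\Sc$, so that $G_0=iP_{12}$. The equation $P_x=[-ik\sigma_3+U,P]$, with $P_{11}\to1$ as $x\to-\infty$, is equivalent to $(\LL-z)(P_{21},P_{12})^{\rm T}=-i{\bf q}$. On $L^2$, the operator $\LL$ differs from the self-adjoint operator $\sigma_3\partial/2i$ by at most $2\|q\|_2^2$ in norm. So for $z=\pm i\kappa$ with $\kappa$ large,
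\[
G_j(z)=\big[(\LL-z)^{-1}\LL^j{\bf q}\big]_2,\qquad \|G_j(z)\|_2\le C\kappa^{-1}\|\LL^j{\bf q}\|_2 .
\]
The bracket in (\ref{exp}) equals $[G_{\ell+2}(i\kappa)-G_{\ell+2}(-i\kappa)]/i\kappa$, and is therefore $O(\kappa^{-2})$ in $L^2$. For bounded $\kappa$ it is uniformly bounded, by (\ref{h}). These bounds are uniform on bounded subsets of $H^{n+2}$. By dominated convergence, the right side of (\ref{exp}) is a continuous map from $H^{n+2}$ to $L^2_{\rm loc}$.

Still for $q\in\Sc$, Cauchy's formula gives $G_0(z)=\frac1{2\pi}\int(P_+-P_-)_{12}\,dk/(k-z)$. Expansion at infinity gives $p_j=\frac1{2\pi}\int k^j(P_+-P_-)_{12}\,dk$, and hence
\be\label{Gj}
G_j(z)=\frac1{2\pi}\int_\R\frac{k^j}{k-z}(P_+-P_-)_{12}\,dk .
\ee
For real $k$, the integral formula for fractional powers~\cite{bal} reads
\[
k^\ell|k|^{2\epsilon}=\frac{\sin\pi\epsilon}\pi\int_0^\infty\Big(\frac{k^{\ell+1}}{k-i\kappa}+\frac{k^{\ell+1}}{k+i\kappa}\Big)\kappa^{2\epsilon-1}d\kappa .
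\]
Restrict these integrals to $[1/j,j]$. This gives admissible functions $\omega_j$ that converge to $\omega$ in $C^1_{\rm loc}$, with uniform polynomial bounds on $\omega_j$ and $\omega_j'$. Take $q_j\in\Sc$ with $q_j\to q_0$ in $H^{n+2}$. By (\ref{W}) and (\ref{Gj}), $\Phi_{t\omega_j}q_j$ solves (\ref{exp}) with the same restriction of the integrals. By Theorem 1 it converges to $q(t)$ in $H^{n+2}$, locally uniformly in $t$. Passing to the limit in the time-integrated equation gives (\ref{exp}).

Finally, $q\mapsto\rho$ is a homeomorphism of $H^{1,1}=\{q:\ q,q_x,xq\in L^2\}$ onto $\{\rho\in H^{1,1}:\ \sup|\rho|<1\}$~\cite{zhou,dz}. For $q_0\in\Sc$ we have $e^{it\omega_j}\rho_0\to e^{it\omega}\rho_0$ in $H^{1,1}$. So $\Phi_{t\omega_j}q_0$ converges to the IST solution, which must be $q(t)$.\done

\sect{Fractional two-soliton solutions and ill-posedness of the focusing hierarchy}For $\sigma=1$, the rule (\ref{flow}) needs values $\Omega(k_j)$ of the dispersion relation at complex points. The multi-soliton solutions of Ref.~\cite{yan} use $\Omega(k)=\sum c_\ell k^\ell|k|^{2\epsilon_\ell}$. The next result applies to this choice and to every other continuous one.

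\stat{Theorem 3}{\it Let $\sigma=1$, and let $\omega$ be given by (\ref{om}) with $c_\ell\epsilon_\ell\ne0$ for some $\ell$. Let $\Omega$ be continuous on $\C^+\cup\R$ and equal to $\omega$ on $\R$, and let multi-solitons evolve by $\gamma_j\mapsto e^{it\Omega(k_j)}\gamma_j$. Then there is a family of two-soliton data that converges in $\Sc$, but whose solutions have no limit in $H^s$ for any $t\ne0$ and any $s\in\R$.}

\pf The even and odd parts of $\omega$ are sums of distinct powers, so $\omega$ is not real analytic at $0$. By the reflection principle, $\Omega$ is not holomorphic in $\C^+$. Fix $k_0\in\C^+$ at which $\Omega$ has no complex derivative, and let $\eta=\im k_0$.

Take $\rho=0$ and two eigenvalues $k_1,k_2$, and put $\eta_j=\im k_j$ and $E_j=\gamma_je^{2ik_jx}$. By (F1), the matrix $M\,{\rm diag}\big(\prod(k-k_j),\prod(k-\bar k_j)\big)$ is a monic quadratic polynomial that annihilates $w_j=(1,-E_j)^{\rm T}$ at $k_j$. With the symmetry of $M$, it factors as $(k-\Lambda_2)(k-\Lambda_1)$, where $\Lambda_j=\bar k_j+2i\eta_j\Pi_j$. Here $\Pi_1$ and $\Pi_2$ are the orthogonal projections onto $w_1$ and $(k_2-\Lambda_1)w_2$. The latter vector is parallel to $Xw_1-Y(\bar E_1,1)^{\rm T}$, with
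\[
X=1+E_2\bar E_1,\qquad Y=(k_2-\bar k_1)\frac{E_2-E_1}{k_2-k_1}.
\]
Hence $q=4\eta_1(\Pi_1)_{12}+4\eta_2(\Pi_2)_{12}$. So $|q|\le2\eta_1+2\eta_2$, and
\be\label{two}
q=-\frac{4}{1+|E_1|^2}\Big[\eta_1\bar E_1+\eta_2\frac{(X-Y\bar E_1)(\bar X\bar E_1+\bar Y)}{|X|^2+|Y|^2}\Big],\qquad |X|^2+|Y|^2\ge1 .
\ee
The last bound follows from $|Y|\ge|E_2-E_1|$.

Choose $\gamma_1=\gamma_2=1$ at $t=0$, and let $k_1=k_0$ and $k_2\to k_0$. For $x\ge0$, the functions $E_1$, $E_2$ and $Y$ converge with all derivatives and decay at a uniform exponential rate. Also $q(-x)=\overline{q(x)}$, since this reflection fixes the $k_j$ and inverts the $\gamma_j$. So the initial data converge in $\Sc$.

At time $t$ we have $E_2=E_1e^{(k_2-k_1)(\mu+2ix)}$, where
\[
\mu=it\,\frac{\Omega(k_2)-\Omega(k_1)}{k_2-k_1}.
\]
Suppose $\mu$ tends to a finite value $\mu_0$ along a sequence. Put $E=e^{it\Omega(k_0)+2ik_0x}$ and $\lambda=2i\eta(\mu_0+2ix)$. Then (\ref{two}) converges, pointwise and boundedly, to the double-pole soliton
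\[
Q_{\mu_0}=-4\eta\bar E\,\frac{2+\bar\lambda+(2-\lambda)|E|^2}{(1+|E|^2)^2+|\lambda E|^2}.
\]
As $x\to+\infty$, $Q_{\mu_0}=-4\eta\bar E\,(2+\bar\lambda+o(1))$. So different values of $\mu_0$ give different limits.

Suppose instead that $\mu\to\infty$ along a sequence. Since $(k_2-k_1)\mu\to0$, we have $|Y|\to\infty$ while $X$ stays bounded, and (\ref{two}) tends to $0$ pointwise and boundedly. But the mass equals $4(\eta_1+\eta_2)$, and the energy $\int(|q_x|^2-|q|^4)$ depends only on $k_1,k_2$. The $H^1$ norms are therefore bounded, and by interpolation every $H^s$ norm stays away from zero. So this sequence has no limit in $H^s$.

By the choice of $k_0$, for each $t\ne0$ the quotient $\mu$ is either unbounded or has two distinct finite limit points. In both cases the solutions do not converge.\done

The real mKdV hierarchy with the $\Omega$ of Ref.~\cite{yan} fails in the same way. Take the real data with $\gamma_j=1$ and $k_{1,2}=i\eta\pm\tau$ or $k_{1,2}=i\eta\pm i\tau$, and let $\tau\downarrow0$. Both families have the same limit at $t=0$. For $t\ne0$ they give different $\mu_0$, because $\bar\partial\Omega=\bar k^{-1}\sum c_\ell\epsilon_\ell k^\ell|k|^{2\epsilon_\ell}$ is nonzero at $i\eta$ for large $\eta$. Replacing $|k|^{2\epsilon}$ by the principal branch of $(k^2)^\epsilon$ does not help. Then $\Omega$ jumps across the imaginary axis, and even the one-soliton solution $-4\eta_1\bar E_1/(1+|E_1|^2)$ is discontinuous in its data.

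\sect{Conclusions and discussions}With the soliton dynamics of Ref.~\cite{yan}, a multi-L\'evy-index or mixed fractional equation (\ref{eq}) is globally well-posed in $H^s(\R)$, $s>-1/2$, exactly when it is defocusing or of integer order. In these cases the solution is a weak limit of iterated Darboux transformations (\ref{dar}), and its $H^s$ norm is bounded uniformly in time and in the dispersion relation.

Three questions remain open. First, uniqueness is proved here for the continuous extension of the solution map, not among all distributional solutions. Second, the optimality of $s>-1/2$ rests on the integer-order members, and we have not shown failure at $s\le-1/2$ for each fractional equation. Third, Theorem 3 leaves room for focusing flows on restricted classes of data, or with a soliton dispersion that does not match $\omega$ on the real axis.

\end{document}
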